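\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\renewcommand{\H}{\mathbf H}
\newcommand{\K}{\mathbf K}
\newcommand{\calX}{\mathcal X}
\newcommand{\calH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\UU}{U}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
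\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Classification of Riemannian symmetric spaces of infinite dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the simply connected Riemannian symmetric spaces modeled on a Hilbert space, with no assumption on the curvature, the rank or the cardinality of a Hilbert basis. Such a space is a Hilbertian product of a flat space and of irreducible spaces. An irreducible space of infinite dimension belongs, up to scaling and duality, to one of ten classical families.

The classification was known for separable spaces whose curvature operator has a fixed sign. We prove that the curvature operator of an irreducible space always has a fixed sign, which answers a question of Duchesne. In particular, the spaces attached to Hermitian forms of finite index are the only irreducible symmetric spaces of infinite dimension, finite rank and non-positive sectional curvature.
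\end{abstract}

\maketitle

\section{Introduction}

Cartan's classification of symmetric spaces is one of the central results of Riemannian geometry. The definition of these spaces makes sense without change for manifolds modeled on a Hilbert space, and each classical series in Cartan's list has an analog in this setting. The purpose of this paper is to show that nothing else appears in infinite dimension.

The most studied examples come from a Hermitian form of signature $(p,\kappa)$ on a Hilbert space over $\K=\R$, $\C$ or $\H$, with $p$ finite and $\kappa$ an infinite cardinal. The positive subspaces of dimension $p$ form a symmetric space $\calX_\K(p,\kappa)$ of non-positive curvature and rank $p$. Gromov drew attention to these spaces \cite[\S6]{Gro}, and group actions on them are now an active subject, see for instance \cite{Duc13,MP,Duc19,Vio,CLT}.

The other classical examples are described by de la Harpe in \cite{dlH}. They are built from $L^*$-algebras, a class of Lie algebras with a compatible Hilbert structure introduced by Schue \cite{Sch1,Sch2}. We list them in Table~\ref{table}. There, $\kappa$ is an infinite cardinal, $p$ is a cardinal with $1\leq p\leq\kappa$, and each group consists of Hilbert--Schmidt perturbations of the identity. Each entry stands for the universal cover of the component of the base point, with the metric given by the trace. The two spaces in a row are dual, that is, they have opposite curvature tensors. For $p$ finite, the first three entries on the left are the spaces $\calX_\K(p,\kappa)$.

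\begin{table}[ht]
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{l|l}
Non-compact type & Compact type\\ \hline
$\OO(p,\kappa)/(\OO(p)\times\OO(\kappa))$ & $\OO(p+\kappa)/(\OO(p)\times\OO(\kappa))$\\
$\UU(p,\kappa)/(\UU(p)\times\UU(\kappa))$ & $\UU(p+\kappa)/(\UU(p)\times\UU(\kappa))$\\
$\Sp(p,\kappa)/(\Sp(p)\times\Sp(\kappa))$ & $\Sp(p+\kappa)/(\Sp(p)\times\Sp(\kappa))$\\
$\GL(\kappa,\R)/\OO(\kappa)$ & $\UU(\kappa)/\OO(\kappa)$\\
$\GL(\kappa,\H)/\Sp(\kappa)$ & $\UU(2\kappa)/\Sp(\kappa)$\\
$\OO^*(2\kappa)/\UU(\kappa)$ & $\OO(2\kappa)/\UU(\kappa)$\\
$\Sp(2\kappa,\R)/\UU(\kappa)$ & $\Sp(\kappa)/\UU(\kappa)$\\
$\OO(\kappa,\C)/\OO(\kappa)$ & $\OO(\kappa)$\\
$\GL(\kappa,\C)/\UU(\kappa)$ & $\UU(\kappa)$\\
$\Sp(2\kappa,\C)/\Sp(\kappa)$ & $\Sp(\kappa)$
\end{tabular}
\medskip
\caption{The classical symmetric spaces of infinite dimension.}\label{table}
\end{table}

Since \cite{dlH}, it has been a natural problem to decide whether this list is complete. It was solved for Hermitian symmetric spaces by Kaup \cite{Kau}, by means of Jordan triple systems. Duchesne \cite{Duc15} solved it for separable spaces whose curvature operator has a fixed sign, by attaching an $L^*$-algebra to such a space. His hypothesis is a priori stronger than a sign condition on the sectional curvature. To our knowledge it had not been removed even in finite rank, and it is still assumed in \cite[\S2]{Duc19} and in the recent paper \cite{Vio}.

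Our main result is the classification in full generality.

\begin{thm}\label{main}
Let $M$ be a simply connected Riemannian symmetric space modeled on a Hilbert space. Then $M$ is isometric to the Hilbertian product of a Hilbert space and of a family of irreducible simply connected symmetric spaces whose sectional curvatures are uniformly bounded. Each irreducible factor either has finite dimension, and thus belongs to Cartan's list, or is homothetic to a space of Table~\ref{table}.

The factors are unique up to order, and every such product is a Riemannian symmetric space.
\end{thm}

In finite dimension, the curvature operator of an irreducible space has a sign because the metric is a multiple of the Killing form. No Killing form is available in infinite dimension. In the introduction of \cite{Duc15}, Duchesne asks whether the tangent space nevertheless splits according to the sign of the curvature operator. The core of this paper is a positive answer.

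\begin{thm}\label{sign}
Let $M$ be a Riemannian symmetric space modeled on a Hilbert space and let $o\in M$. There is an orthogonal decomposition $T_oM=V_0\oplus V_+\oplus V_-$ such that the curvature tensor is the direct sum of its restrictions, vanishes on $V_0$, and has non-negative curvature operator on $V_+$ and non-positive curvature operator on $V_-$.

Moreover, $T_oM$ is the closure of a directed union of finite dimensional Lie triple subsystems.
\end{thm}

\begin{cor}\label{rank}
A symmetric space has non-positive (resp.\ non-negative) sectional curvature if and only if it has non-positive (resp.\ non-negative) curvature operator.

A simply connected symmetric space of non-positive sectional curvature and finite rank is a finite product of a Euclidean space, of finite dimensional symmetric spaces of non-compact type, and of spaces homothetic to some $\calX_\K(p,\kappa)$.
\end{cor}

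So the statements of \cite{Duc15}, \cite[\S2]{Duc19} and \cite{Vio} that assume a non-positive curvature operator hold under the usual assumption of non-positive sectional curvature. The rigidity theorems proved for the spaces $\calX_\K(p,\kappa)$ cover all irreducible non-positively curved symmetric spaces of infinite dimension and finite rank.\\

The proof starts from the planes whose sectional curvature is largest in absolute value. In finite dimension, they are tangent to the spheres found by Helgason \cite{Hel} or to their duals, and they correspond to the longest restricted roots. In infinite dimension the supremum need not be attained. It is attained in an ultrapower, but a plane found there may be unrelated to the original space. We use the ultrapower only to turn Whitehead's lemma for $\fsl_2$ into a uniform estimate on the Hessian of the sectional curvature. This estimate makes the gradient flow converge in the original space, to a totally geodesic plane of almost maximal curvature.

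From this plane we obtain an element $E$ of the complexified Lie algebra such that $(\ad E)^2$ takes its values in $\C E$. Such elements are called extremal. Finitely many of them always generate a finite dimensional Lie algebra, by a theorem of Cohen, Steinbach, Ushirobira and Wales \cite{CSUW} that rests on work of Zelmanov and Kostrikin \cite{ZK}. This provides enough finite dimensional subspaces to use the Killing form after all. Extremal elements were used earlier to study Banach--Lie algebras by Fern\'andez L\'opez \cite{FL}. The last step, from Theorem~\ref{sign} to the list, follows the approach of \cite{Duc15} and relies on the known structure of Hilbert--Lie algebras.

\begin{rem}
No space is assumed to be separable. Apart from Section~\ref{manifolds}, the arguments concern the curvature tensor at one point. So Theorem~\ref{sign} also holds for locally symmetric manifolds.
\end{rem}

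\begin{rem}
Our metrics are strong, that is, they define the Hilbert topology of the tangent spaces. This makes the curvature tensor continuous, and some such condition is needed. For example, the space of $L^2$ maps from $[0,1]$ to the hyperbolic plane is a CAT(0) space with a symmetry at each point, but it is a continuous product of planes rather than a Hilbertian one.
\end{rem}

\tableofcontents

\section{Symmetric spaces and their tangent triples}

\subsection{Hilbert triples}
We begin with the algebraic structure carried by the tangent space of a symmetric space.

\begin{defn}\label{triple}
A \emph{Hilbert triple} is a real Hilbert space $V$ with a continuous trilinear map $(x,y,z)\mapsto[x,y,z]\in V$ such that the operators $[x,y]\colon z\mapsto[x,y,z]$ satisfy the following.
\begin{enumerate}
\item The operator $[x,y]$ is skew-adjoint and $[x,y]=-[y,x]$.
\item One has $[x,y,z]+[y,z,x]+[z,x,y]=0$.
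\item Each $A=[x,y]$ is a derivation: $A[a,b,c]=[Aa,b,c]+[a,Ab,c]+[a,b,Ac]$.
\end{enumerate}
A \emph{subtriple} is a linear subspace, not necessarily closed, that is stable under the product. The triple is \emph{flat} if the product vanishes.
\end{defn}

As for any curvature tensor, (1) and (2) imply
\begin{equation}\label{pair}
\la[x,y,z],w\ra=\la[z,w,x],y\ra .
\end{equation}
We define the Jacobi operator $J_x$ and the function $q$ by
$$J_xy=[y,x,x],\qquad q(x,y)=\la J_xy,y\ra.$$
The operator $J_x$ is self-adjoint and $q(x,y)=q(y,x)$. The product is recovered from $q$ by the usual polarization formula. In particular, $V$ is flat if and only if $q=0$.

Let $\fk$ be the linear span of the operators $[x,y]$, with no closure taken. It is a Lie algebra, and $\fg=\fk\oplus V$ is a Lie algebra with $[A,x]=Ax$ for $A\in\fk$ and $x\in V$. In $\fg$, one has $J_xy=[x,[x,y]]$. The bracket is continuous for the sum of the operator norm on $\fk$ and the norm $|\cdot|$ of $V$. We denote by $\theta$ the automorphism of $\fg$ equal to $\Id$ on $\fk$ and to $-\Id$ on $V$. For $A\in\fk$ and $t\in\R$, the operator $e^{tA}$ is an orthogonal automorphism of the triple $V$, so it induces an automorphism of $\fg$.

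By \eqref{pair}, there is a well-defined symmetric bilinear form $B$ on $\fk$ such that
$$B(A,[x,y])=\la Ax,y\ra .$$
It is non-degenerate and $B([x,y],[x,y])=-q(x,y)$. We extend it to $\fg$ by the scalar product on $V$, with $\fk$ orthogonal to $V$. The extension is invariant under $\ad\fg$. We say that $V$ has \emph{non-negative} or \emph{non-positive curvature operator} if $B$ has this sign on $\fk$. Being non-degenerate, $B$ is then definite on $\fk$.

An \emph{ideal} of $V$ is a closed $\fk$-invariant subspace. The triple is \emph{irreducible} if it is not flat and its only ideals are $0$ and $V$. Multiplying the product by a non-zero real number gives a Hilbert triple with the same $\fk$, the same subtriples and the same ideals. Multiplying it by $-1$ gives the \emph{dual} triple and changes the sign of $B$ on $\fk$.

\begin{lem}\label{ideal}
If $W$ is an ideal of $V$ then so is $W^\perp$, and the product of $V$ is the direct sum of its restrictions to $W$ and $W^\perp$. In particular, any ideal of $W$ is an ideal of $V$.
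\end{lem}

\begin{proof}
The first claim holds because $\fk$ consists of skew-adjoint operators. If $x\in W$ and $y\in W^\perp$ then $[x,y]=0$ by \eqref{pair}. If moreover $x'\in W$ then $[x,x',y]=-[x',y,x]-[y,x,x']=0$. The same holds with $W$ and $W^\perp$ exchanged.
\end{proof}

\subsection{From manifolds to triples}\label{manifolds}
Our Riemannian manifolds are modeled on real Hilbert spaces and carry smooth strong metrics, as in \cite{Kli,Lan}. Such a manifold is a \emph{symmetric space} if it is connected and each point is fixed by an involutive isometry whose differential there is $-\Id$.

We normalize the curvature tensor $R$ so that an orthonormal pair $x,y$ has sectional curvature $\la R(x,y)y,x\ra$. The \emph{curvature operator} at $o$ is the symmetric form $(x\wedge y,z\wedge w)\mapsto\la R(x,y)w,z\ra$ on the algebraic exterior square of $T_oM$. We set
$$[x,y,z]=-R(x,y)z.$$
With this convention, the sectional curvature is $-q$ and the curvature operator is the pull-back of $B$ under $x\wedge y\mapsto[x,y]$.

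The following facts are standard, and we only recall why they hold.

\begin{prop}\label{standard}
Let $M$ be a symmetric space and $o\in M$.
\begin{enumerate}
\item The space $M$ is homogeneous and complete, $R$ is parallel, and $T_oM$ is a Hilbert triple, called the \emph{tangent triple} of $M$.
\item If $M$ and $M'$ are simply connected symmetric spaces, any isometric isomorphism of triples $T_oM\to T_{o'}M'$ is the differential of a unique isometry $M\to M'$.
\item Any Hilbert triple is the tangent triple of a simply connected symmetric space.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), see \cite[\S3]{Duc15}. Axiom (3) of Definition~\ref{triple} is the Ricci identity for the parallel tensor $R$.

For (2), let $\phi$ be the isomorphism. The Jacobi equation has constant coefficients in a parallel frame, so $\exp_{o'}\circ\phi\circ\exp_o^{-1}$ is an isometry between small balls. By homogeneity, the radius of these balls can be chosen independently of the base points and of $\phi$. So the germ can be continued along all paths, and it extends to $M$ by simple connectedness. The same construction for $\phi^{-1}$ gives the inverse map.

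For (3), Lemma~\ref{ideal} allows us to split off the flat ideal of vectors killed by $\fk$, which is the tangent triple of a Hilbert space. The completion of the normed Lie algebra $\fg$ then has trivial center. So it is the Lie algebra of a simply connected Banach--Lie group $G$ \cite{EK}, and $\theta$ integrates to $G$. The quotient of $G$ by the identity component of $G^\theta$, with the invariant metric defined by the scalar product of $V$, is the required space, see \cite[\S3]{Nee02}.
\end{proof}

A symmetric space is \emph{irreducible} if its tangent triple is. The \emph{Hilbertian product} of complete pointed metric spaces $(M_i,o_i)$ is the set of families $(m_i)$ with $\sum d(m_i,o_i)^2<\infty$, endowed with the $\ell^2$ distance. It is the completion of the set of families with $m_i=o_i$ for all but finitely many $i$.

\begin{prop}\label{product}
Let $M$ be a simply connected symmetric space whose tangent triple $V$ is the Hilbert sum of ideals $V_i$, $i\in I$. Then $M$ is isometric to the Hilbertian product of the simply connected symmetric spaces $M_i$ with tangent triples $V_i$.
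\end{prop}

\begin{proof}
For a finite subset $S\subset I$, let $M_S=\prod_{i\in S}M_i$. Let $V^S$ be the orthogonal complement of $\bigoplus_{i\in S}V_i$ and let $M^S$ be the simply connected symmetric space with tangent triple $V^S$. By Lemma~\ref{ideal} and Proposition~\ref{standard}, there is an isometry $M_S\times M^S\to M$ whose differential at the base point is the identity of $V$. We get distance preserving, totally geodesic embeddings $M_S\to M$. They are compatible when $S$ increases, because they are determined by their differentials. Since $M$ is complete, they extend to a distance preserving map from the Hilbertian product to $M$, with closed image.

It remains to see that this image is dense. Let $c\colon[0,1]\to M$ be a smooth path starting at $o$, and let $u(t)\in V$ be the parallel transport of $c'(t)$ back to $o$ along $c$. The distribution tangent to the factor $M^S$ is parallel. So the projection of $c$ to $M^S$ has length $\int_0^1|P^Su(t)|\,dt$, where $P^S$ is the orthogonal projection onto $V^S$. As $S$ increases, $P^S$ tends to $0$ uniformly on the compact set $u([0,1])$. Thus the distance from $c(1)$ to $M_S$ tends to $0$.
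\end{proof}

\section{Planes of almost maximal curvature}

\subsection{Critical pairs}
Let $V$ be a Hilbert triple and let $P\subset V\times V$ be the product of two unit spheres. The tangent space of $P$ at $p=(x,y)$ is $T_p=x^\perp\times y^\perp$. The vector field
$$G(p)=\bigl(J_yx-q(p)x,\ J_xy-q(p)y\bigr)\in T_p$$
is half the gradient of $q$ on $P$. We call $p$ a \emph{critical pair} if $G(p)=0$. For $\xi=(u,v)\in T_p$, we set $h_p(\xi)=\la dG_p(\xi),\xi\ra$. This is half the Hessian of $q$. Using \eqref{pair}, one finds
\begin{equation}\label{hess}
h_p(\xi)=q(u,y)+q(x,v)-q(x,y)|\xi|^2+2\la[x,v,y]+[x,y,v],u\ra .
\end{equation}
At a critical pair, $dG_p$ maps $T_p$ to itself and is the self-adjoint operator associated to $h_p$.

The groups $e^{tA}$, for $A\in\fk$, act on $P$ and preserve $q$. We write
$$\fk p=\{(Ax,Ay),\ A\in\fk\}\subset T_p .$$
By invariance, $G(p)$ is orthogonal to $\fk p$ for every $p\in P$. If $p$ is critical then $G(e^{tA}p)=0$ for all $t$, so $\fk p\subset\ker dG_p$.

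Let $x,y$ be elements of any real Lie algebra with $[x,[x,y]]=4y$ and $[y,[y,x]]=4x$. Then the elements
\begin{equation}\label{sl2}
x,\qquad e=\tfrac12y+\tfrac14[x,y],\qquad f=\tfrac12y-\tfrac14[x,y]
\end{equation}
satisfy $[x,e]=2e$, $[x,f]=-2f$ and $[e,f]=x$. In particular, a critical pair with $q(x,y)=4$ defines a homomorphism $\fsl_2(\R)\to\fg$.

\begin{lem}\label{locfin}
Let $(x,y)$ be a critical pair with $q(x,y)=4$. Then $\fg$ is the union of its finite dimensional $\fsl_2(\R)$-submodules. In particular, $\ad x$ is diagonalizable on $\fg$ with integer eigenvalues.
\end{lem}

\begin{proof}
The operators $H=\ad x$, $E=\ad e$ and $F=\ad f$ are bounded on the normed space $\fg$. The relation $[H,E^n]=2nE^n$ gives $n\|E^n\|\leq\|H\|\,\|E^n\|$. So $E^n=0$ for $n>\|H\|$, and likewise $F^n=0$. Fix such an $n$ and put $\Pi(t)=t(t-1)\cdots(t-n+1)$. On $\ker E$ one has the classical identity $E^nF^n=n!\,\Pi(H)$, so $\Pi(H)$ vanishes on $\ker E$. Since $\Pi(H)E^k=E^k\Pi(H+2k)$, the operator $\Pi(H+2k)$ maps $\ker E^{k+1}$ into $\ker E^k$. Thus $H$ is annihilated by the polynomial $\prod_{k<n}\Pi(t+2k)$. By the Poincar\'e--Birkhoff--Witt theorem, the submodule generated by $X\in\fg$ is spanned by the vectors $F^aH^bE^cX$, so it has finite dimension.
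\end{proof}

The next lemma says that the Hessian can only degenerate along the orbits.

\begin{lem}\label{whitehead}
Let $p$ be a critical pair such that $q(p)>0$ and $h_p\leq0$ on $T_p$. If $\xi\in T_p$ satisfies $h_p(\xi)=0$ then $\xi\in\fk p$.
\end{lem}

\begin{proof}
Multiplying the product by a positive number, we may assume that $q(p)=4$. Write $p=(x,y)$ and $\xi=(u,v)$. Since $h_p$ is semi-definite, $dG_p(\xi)=0$. Since $dq_p=0$, this reads
$$[u,y,y]+[x,v,y]+[x,y,v]=4u,\qquad [v,x,x]+[y,u,x]+[y,x,u]=4v.$$
In other words, the elements $\tilde x=x+tu$ and $\tilde y=y+tv$ of the Lie algebra $\fg\otimes\R[t]/(t^2)$ satisfy $[\tilde x,[\tilde x,\tilde y]]=4\tilde y$ and $[\tilde y,[\tilde y,\tilde x]]=4\tilde x$. By \eqref{sl2}, they define a homomorphism $\phi+t\psi$ from $\fsl_2(\R)$ to this Lie algebra. Here $\phi$ is the homomorphism defined by $(x,y)$, and $\psi\colon\fsl_2(\R)\to\fg$ is a $1$-cocycle for the action through $\phi$.

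By Lemma~\ref{locfin}, $\psi$ takes its values in a finite dimensional submodule. Whitehead's lemma gives $Z\in\fg$ such that $\psi(X)=[Z,\phi(X)]$ for all $X\in\fsl_2(\R)$. As $y=e+f$, we get $u=[Z,x]$ and $v=[Z,y]$. Let $A$ be the component of $Z$ in $\fk$. Taking components in $V$, we obtain $u=Ax$ and $v=Ay$.
\end{proof}

\subsection{Existence of critical pairs}
We say that $V$ is \emph{normalized} if $\sup_P|q|=\sup_Pq=4$. Any non-flat triple becomes normalized after its product is multiplied by a suitable real number, possibly negative.

\begin{prop}\label{gap}
Let $V$ be a normalized Hilbert triple. There is $\varepsilon\in(0,1)$ such that
$$h_p(\xi)\leq-\varepsilon|\xi|^2$$
for every $p\in P$ with $q(p)>4-\varepsilon$ and every $\xi\in T_p$ orthogonal to $\fk p$.
\end{prop}

\begin{proof}
Otherwise, there are points $p_n\in P$ and unit vectors $\xi_n\in T_{p_n}$ orthogonal to $\fk p_n$ such that $q(p_n)\to4$ and $h_{p_n}(\xi_n)>-1/n$. Let $W$ be the Hilbert space ultrapower of $V$ along a non-principal ultrafilter $\omega$ on the integers. The product of $V$ is bounded, so it induces termwise a product on $W$. This makes $W$ a normalized Hilbert triple.

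The sequences $(p_n)$ and $(\xi_n)$ define a pair $p$ of unit vectors of $W$ and a unit tangent vector $\xi$ at $p$. We have $q(p)=4$, and $h_p(\xi)\geq0$ by \eqref{hess}. Since $p$ is a maximum of $q$, it is a critical pair and $h_p\leq0$. Thus $h_p(\xi)=0$. Lemma~\ref{whitehead}, applied to $W$, gives $\xi=Ap$ for a finite sum $A=\sum_j[a_j,b_j]$ with $a_j,b_j\in W$.

Represent $a_j$ and $b_j$ by bounded sequences $(a_{j,n})$ and $(b_{j,n})$ in $V$, and put $A_n=\sum_j[a_{j,n},b_{j,n}]\in\fk$. Then
$$1=\la\xi,Ap\ra=\lim_\omega\la\xi_n,A_np_n\ra=0,$$
a contradiction.
\end{proof}

We can now find, in $V$ itself, a substitute for a longest root.

\begin{thm}\label{root}
Let $V$ be a non-flat Hilbert triple. After multiplying the product by a non-zero real number, there is a critical pair $(x,y)$ with $q(x,y)=4$ such that
\begin{enumerate}
\item $|q(a,b)|\leq6|a|^2|b|^2$ for all $a,b\in V$;
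\item $[x,v,w]+[x,w,v]=8\la v,w\ra x$ for all $v,w\in\ker(J_x-4)$.
\end{enumerate}
\end{thm}

\begin{proof}
We first normalize $V$ and take $\varepsilon$ from Proposition~\ref{gap}. Choose $p_0\in P$ with $q(p_0)>4-\varepsilon$. The vector field $G$ is bounded and Lipschitz on the closed submanifold $P$, so its integral curve $p_t$ through $p_0$ is defined for all $t\geq0$. The function $q(p_t)$ is non-decreasing, and $G(p_t)$ is orthogonal to $\fk p_t$. Therefore
$$\frac{d}{dt}|G(p_t)|^2=2h_{p_t}\bigl(G(p_t)\bigr)\leq-2\varepsilon|G(p_t)|^2 .$$
So the speed of the curve decays exponentially, and $p_t$ converges in norm to a critical pair $p=(x,y)$. Its value $c=q(p)$ satisfies $c>4-\varepsilon>3$.

The closure of $\fk p$ lies in the kernel of the self-adjoint operator $dG_p$, and $h_p\leq0$ on its orthogonal complement by Proposition~\ref{gap}. Hence $h_p\leq0$ on $T_p$.

Let $Y=\ker(J_x-c)$ and consider the symmetric bilinear map $N\colon Y\times Y\to V$ given by
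$$N(v,w)=[x,v,w]+[x,w,v]-2c\la v,w\ra x .$$
We claim that $N=0$. Since $p$ is critical, $y\in Y$ and $N(y,y)=0$. Let $v\in Y$ be orthogonal to $y$. By \eqref{hess}, $h_p(0,v)=q(x,v)-c|v|^2=0$. So Lemma~\ref{whitehead} gives $A\in\fk$ with $Ax=0$ and $Ay=v$. This skew-adjoint derivation commutes with $J_x$, so it preserves $Y$, and
$$A\,N(w,w')=N(Aw,w')+N(w,Aw')\qquad\text{for all }w,w'\in Y.$$
Taking $w=w'=y$ gives $N(y,v)=0$. As $v$ was arbitrary, $N(y,\cdot)=0$ on $Y$. Taking now $w=y$ and any $w'$ gives $N(v,w')=0$. This proves the claim.

We finally multiply the product by $4/c$. Then $q(x,y)=4$, the claim becomes (2), and (1) holds because $16/c<6$.
\end{proof}

\subsection{Irreducible factors}
A first consequence is a de Rham decomposition.

\begin{thm}\label{derham}
Any Hilbert triple $V$ is the Hilbert sum of a flat ideal $V_0$ and of irreducible ideals $V_i$. Every irreducible ideal of $V$ is one of the $V_i$.
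\end{thm}

\begin{proof}
We first show that a non-flat triple $V$ has an irreducible ideal. Take $(x,y)$ as in Theorem~\ref{root}. Let $W$ be any ideal, and let $x',y'$ be the projections of $x,y$ on $W$. By Lemma~\ref{ideal}, $J_{x'}y'=4y'$ and $J_{y'}x'=4x'$. If $x'\neq0$ then $y'\neq0$, and
$$4|y'|^2=q(x',y')\leq6|x'|^2|y'|^2 ,$$
so $|x'|^2\geq2/3$. The same holds for $W^\perp$. Since $|x|=1$, the vector $x$ lies in $W$ or in $W^\perp$.

Let $W_x$ be the smallest ideal containing $x$. It contains $4y=[y,x,x]$, so it is not flat. If $W$ is an ideal of $W_x$, then either $x\in W$ and $W=W_x$, or $W_x\subset W^\perp$ and $W=0$. Thus $W_x$ is irreducible.

Now take a maximal family $(V_i)$ of pairwise orthogonal irreducible ideals of $V$. The orthogonal complement $V_0$ of their sum has no irreducible ideal, so it is flat. If $W$ is an irreducible ideal, choose $w,w'\in W$ with $[w,w']\neq0$. This operator takes its values in $W$, kills $V_0$ and preserves each $V_i$. So $W\cap V_i\neq0$ for some $i$, and $W=V_i$.
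\end{proof}

\section{Finite dimensional subtriples and the sign of the curvature operator}

\subsection{Extremal elements}
A non-zero element $E$ of a complex Lie algebra $\mathfrak l$ is \emph{extremal} if $[E,[E,\mathfrak l]]\subset\C E$. We use the following result, which holds over any field of characteristic different from $2$.

\begin{thm}[\cite{CSUW}, based on \cite{ZK}]\label{csuw}
A Lie algebra generated by finitely many extremal elements has finite dimension.
\end{thm}

\begin{prop}\label{extremal}
Let $V$, $x$ and $y$ be as in the conclusion of Theorem~\ref{root}. The complexification $\fg_\C$ contains an extremal element whose component in $V_\C$ is not zero.
\end{prop}

\begin{proof}
By Lemma~\ref{locfin}, $\fg=\bigoplus_{j\in\mathbf Z}\fg_j$ with $\fg_j=\ker(\ad x-j)$, and $[\fg_j,\fg_k]\subset\fg_{j+k}$. Let $A+v$ be a non-zero element of $\fg_j$, with $j\neq0$, $A\in\fk$ and $v\in V$. Then $[x,v]=jA$ and $[x,A]=jv$, so $v\neq0$ and $J_xv=j^2v$. Theorem~\ref{root}(1) gives $j^2\leq6$. Therefore $\fg_j=0$ for $|j|>2$. The same computation shows that
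$$\fg_{\pm2}=\{e_\pm(v),\ v\in Y\},\qquad\text{where } Y=\ker(J_x-4)\text{ and } e_\pm(v)=v\pm\tfrac12[x,v].$$

Let us compute the product on $\R x\oplus Y$. Let $u,v,w\in Y$. Since $Y\subset\fg_2+\fg_{-2}$ and $\fg_{\pm4}=0$, we have $[v,w]\in\fg_0$, that is $[v,w,x]=0$. By Axiom (2) of Definition~\ref{triple}, $[x,v,w]=[x,w,v]$. So Theorem~\ref{root}(2) gives
\begin{equation}\label{xvw}
[x,v,w]=4\la v,w\ra x .
\end{equation}
The derivation $A=[x,v]$ thus satisfies $Ax=-4v$, $Aw=4\la v,w\ra x$ and $Au=4\la v,u\ra x$. Applying it to the identity $[x,w,u]=4\la w,u\ra x$, we get
$$-4[v,w,u]-16\la v,u\ra w=-16\la w,u\ra v,$$
that is
\begin{equation}\label{vwu}
[v,w,u]=4\la w,u\ra v-4\la v,u\ra w .
\end{equation}
We also get $[[x,v],[x,w]]=[Ax,w]+[x,Aw]=-4[v,w]$. Together with \eqref{xvw}, this yields
$$[e_+(v),e_-(w)]=2[v,w]+4\la v,w\ra x .$$
Since $[v,w]$ kills $x$, we have $[[v,w],e_+(v)]=e_+([v,w,v])$. Using \eqref{vwu}, we conclude that
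\begin{equation}\label{quad}
[e_+(v),[e_+(v),e_-(w)]]=8\la v,v\ra e_+(w)-16\la v,w\ra e_+(v).
\end{equation}
This identity extends to $v,w\in Y_\C$, where $\la\cdot,\cdot\ra$ now denotes the complex bilinear extension of the scalar product.

If $Y=\R y$, we take $v=y$. Otherwise we take $v=y+\sqrt{-1}\,y'$, where $y'\in Y$ is a unit vector orthogonal to $y$, so that $\la v,v\ra=0$. Let $E=e_+(v)$. In both cases, \eqref{quad} shows that $(\ad E)^2$ maps $\fg_{-2}$ into $\C E$. For $j>-2$, it maps $\fg_j$ into the complexification of $\fg_{j+4}=0$. So $E$ is extremal, and its component in $V_\C$ is $v$.
\end{proof}

\begin{thm}\label{dense}
An irreducible Hilbert triple $V$ has a dense subtriple $U$ in which every finite subset is contained in a finite dimensional subtriple.
\end{thm}

\begin{proof}
The statement does not change when the product is multiplied by a non-zero number, so we may assume the conclusion of Theorem~\ref{root}. Let $\mathfrak l$ be the complex subalgebra of $\fg_\C$ generated by all extremal elements, and let $U=\mathfrak l\cap V$. This is a subtriple. A finite subset of $U$ lies in a subalgebra generated by finitely many extremal elements. This subalgebra has finite dimension by Theorem~\ref{csuw}, and its intersection with $V$ is a finite dimensional subtriple of $U$.

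Every linear or antilinear automorphism of $\fg_\C$ permutes the extremal elements, hence preserves $\mathfrak l$. Let $v\neq0$ be the component in $V_\C$ of the element given by Proposition~\ref{extremal}. Using $\theta$ and the complex conjugation, we see that $\mathfrak l$ contains the real and imaginary parts of $v$. So $U\neq0$. Moreover, $U$ is invariant under $e^{tA}$ for all $A\in\fk$ and $t\in\R$. Its closure is therefore a non-zero ideal, which must be $V$.
\end{proof}

\subsection{The sign of the curvature operator}
We need Cartan's splitting in finite dimension, in a form that is compatible with inclusions. For a finite dimensional Hilbert triple $F$, let $F_-$ be the span of all eigenvectors of the operators $J_a|_F$, $a\in F$, with a positive eigenvalue. Let $F_+$ be the span of those with a negative eigenvalue. Clearly, if $F$ is a subtriple of $F'$ then $F_\pm\subset F'_\pm$.

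\begin{lem}\label{cartan}
A finite dimensional Hilbert triple $F$ is the orthogonal sum of a flat ideal and of $F_+$ and $F_-$. These are ideals, with non-negative and non-positive curvature operator respectively.
\end{lem}

\begin{proof}
Assume first that $F$ is irreducible, and let $\beta$ be the Killing form of its Lie algebra $\fk\oplus F$. For $A\in\fk\setminus\{0\}$, we have $\beta(A,A)=\tr_\fk(\ad A)^2+\tr_FA^2<0$, because $\fk\subset\mathfrak{so}(F)$. By irreducibility, $\beta=s\la\cdot,\cdot\ra$ on $F$ for some $s\in\R$. Then
$$\beta(A,[x,y])=\beta(Ax,y)=sB(A,[x,y]),$$
so $\beta=sB$ on $\fk$. Thus $s\neq0$ and $B$ is definite on $\fk$.

In general, $F$ is the orthogonal sum of a flat ideal and of irreducible ones. On an irreducible factor with $B<0$, all Jacobi operators are non-negative and some of them are not zero. On a factor with $B>0$, they are non-positive. So $F_-$ is contained in the sum of the factors of the first kind, and meets each of them non-trivially. It is invariant under the automorphisms $e^{tA}$, so it is an ideal, and hence it equals this sum. The same argument applies to $F_+$.
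\end{proof}

\begin{thm}\label{definite}
The curvature operator of an irreducible Hilbert triple is non-negative or non-positive.
\end{thm}

\begin{proof}
Let $U\subset V$ be given by Theorem~\ref{dense}. Its finite dimensional subtriples $F$ form a directed family with union $U$. The unions $U_+=\bigcup_FF_+$ and $U_-=\bigcup_FF_-$ are therefore linear subspaces. By Lemma~\ref{cartan}, they are orthogonal, and they are invariant under $[a,b]$ for all $a,b\in U$. As $U$ is dense and the product is continuous, their closures are orthogonal ideals of $V$. So one of them is zero.

Suppose that $U_+=0$. Then every $F$ has non-positive curvature operator, which means that
$$\sum_{j,k}\la[a_j,b_j,a_k],b_k\ra\leq0$$
for all finite families $(a_j)$, $(b_j)$ in $U$. By density, the inequality holds for families in $V$. Its left hand side is $B(A,A)$ for $A=\sum_j[a_j,b_j]$, so $B\leq0$ on $\fk$. The case $U_-=0$ is symmetric.
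\end{proof}

\begin{proof}[Proof of Theorem~\ref{sign}]
Decompose the tangent triple as in Theorem~\ref{derham}. Let $V_+$ (resp.\ $V_-$) be the closed sum of the irreducible ideals with non-negative (resp.\ non-positive) curvature operator. The first assertion follows from Theorem~\ref{definite} and Lemma~\ref{ideal}. For the second one, take the algebraic sum of $V_0$ and of the dense subtriples of the $V_i$ given by Theorem~\ref{dense}.
\end{proof}

\section{Classification of the irreducible spaces}

It remains to identify the irreducible triples of infinite dimension. For separable spaces, one could now quote \cite{Duc15}. We give a short argument along the same lines that works for all cardinals.

A \emph{Hilbert--Lie algebra} is a real Hilbert space with a continuous Lie bracket for which all operators $\ad X$ are skew-adjoint. It is \emph{simple} if it is not abelian and has no closed ideal other than $0$ and itself. For a Hilbert space $\calH$ over $\K$, the skew-adjoint Hilbert--Schmidt operators form a Hilbert--Lie algebra $\fu^2(\calH)$. The first two points below are due to Schue \cite{Sch1,Sch2}, with the non-separable case completed in \cite{CGM,Neh,Stu}. All three can be found in \cite[\S1]{Nee14}.

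\begin{thm}\label{schue}
\leavevmode
\begin{enumerate}
\item A Hilbert--Lie algebra with trivial center is a Hilbert sum of simple ideals.
\item A simple Hilbert--Lie algebra of infinite dimension is isomorphic, as a topological Lie algebra, to $\fu^2(\calH)$ for some Hilbert space $\calH$ over $\R$, $\C$ or $\H$.
\item For $\calH$ of infinite dimension, any continuous automorphism of $\fu^2(\calH)$ has the form $X\mapsto sXs^{-1}$, where $s$ is a unitary operator or, when $\K=\C$, possibly an antiunitary one.
\end{enumerate}
\end{thm}

\begin{lem}\label{completion}
Let $V$ be an irreducible Hilbert triple with non-negative curvature operator. The completion $\fu$ of $\fg$ for the scalar product $B$ is a Hilbert--Lie algebra. Either $\fu$ is simple, or $\fu=\fu'\oplus\theta\fu'$ for a simple ideal $\fu'$.
\end{lem}

\begin{proof}
We write $|\cdot|$ for the norm defined by $B$ and $\|\cdot\|$ for the operator norm on $V$. There is a constant $C$ such that $|[x,y]|^2=-q(x,y)\leq C^2|x|^2|y|^2$ for $x,y\in V$. For $A\in\fk$, the identity $\la Ax,y\ra=B(A,[x,y])$ then gives $\|A\|\leq C|A|$.

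It remains to bound the bracket of $\fk$. Let $T=\ad A$ and let $A'\in\fk$ with $|A'|=1$. Since $T^n[x,y]=\sum_k\binom nk[A^kx,A^{n-k}y]$, there is a constant $C'$, depending on $A'$, such that $|T^nA'|\leq C'(2\|A\|)^n$ for all $n$. Since $T$ is skew-symmetric for $B$, we have $|T^nA'|^2\leq|T^{2n}A'|$. Hence
$$|TA'|^{2^k}\leq|T^{2^k}A'|\leq C'(2\|A\|)^{2^k}$$
for all $k$, and $|TA'|\leq2\|A\|\leq2C|A|$. So the bracket extends continuously to $\fu=\overline\fk\oplus V$, which is a Hilbert--Lie algebra. The involution $\theta$ extends as an isometric automorphism.

The center of $\fu$ is $\theta$-invariant. It meets $V$ trivially because $V$ is irreducible. A central element of $\overline\fk$ is orthogonal to every $[x,y]$, so it is zero. Thus the center is trivial, and by Theorem~\ref{schue}(1) there is a simple ideal $\fu'$. The ideal $\theta\fu'$ is equal or orthogonal to $\fu'$, so $\mathfrak i=\fu'+\theta\fu'$ is a closed $\theta$-invariant ideal. Then $V$ is the sum of its ideals $V\cap\mathfrak i$ and $V\cap\mathfrak i^\perp$, so it lies in $\mathfrak i$ or in $\mathfrak i^\perp$. Since $V$ generates a dense subalgebra and $\mathfrak i\neq0$, we get $\mathfrak i=\fu$.
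\end{proof}

\begin{thm}\label{list}
Let $V$ be an irreducible Hilbert triple of infinite dimension. After its scalar product is multiplied by a positive constant, $V$ is isometrically isomorphic to the tangent triple of a space of Table~\ref{table}.
\end{thm}

\begin{proof}
The left column of the table is dual to the right one. By Theorem~\ref{definite}, we may thus assume that $V$ has non-negative curvature operator. Then $V$ is the $(-1)$-eigenspace of $\theta$ in the Hilbert--Lie algebra $\fu$ of Lemma~\ref{completion}, with the product $[[x,y],z]$.

If $\fu=\fu'\oplus\theta\fu'$, the map $X\mapsto X-\theta X$ identifies $V$ with $\fu'\simeq\fu^2(\calH)$. We get the groups $\OO(\kappa)$, $\UU(\kappa)$ and $\Sp(\kappa)$.

Otherwise, Theorem~\ref{schue} gives $\fu\simeq\fu^2(\calH)$ and $\theta X=sXs^{-1}$. As $\theta^2=\Id$, the operator $s^2$ commutes with $\fu^2(\calH)$, so it is a central scalar of modulus one. If $\K=\C$ and $s$ is linear, we can multiply $s$ by a scalar to get $s^2=\Id$. If $s$ is antilinear, the scalar $s^2$ commutes with $s$, so it is real. We are left with the following cases.
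\begin{itemize}
\item The operator $s$ is linear and $s^2=\Id$. Its two eigenspaces are non-zero because $V\neq0$. If their dimensions are $p\leq\kappa$, we get the three Grassmannians at the top of the right column.
\item One has $\K=\C$ and $s$ is antilinear. It is a real structure if $s^2=\Id$ and a quaternionic structure if $s^2=-\Id$. We get $\UU(\kappa)/\OO(\kappa)$ and $\UU(2\kappa)/\Sp(\kappa)$.
\item One has $\K=\R$ and $s^2=-\Id$. Then $s$ is a complex structure, and we get $\OO(2\kappa)/\UU(\kappa)$.
\item One has $\K=\H$ and $s^2=-\Id$. Then $\calH$ is obtained by extension of scalars from the complex Hilbert space $\{\xi\in\calH,\ s\xi=\xi i\}$, and we get $\Sp(\kappa)/\UU(\kappa)$.
\end{itemize}

In every case we have a continuous isomorphism of triples from $V$ onto the tangent triple of the model. The pull-back of the scalar product of the model is given by a bounded positive operator on $V$ that commutes with $\fk$. The ranges of its spectral projections are ideals, so this operator is a scalar.
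\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{derham} and Proposition~\ref{product}, $M$ is the Hilbertian product of a Hilbert space and of irreducible simply connected symmetric spaces $M_i$. Their sectional curvatures are bounded by the norm of the curvature tensor of $M$. Multiplying a metric by a constant does not change the tensor $R$. So by Theorem~\ref{list} and Proposition~\ref{standard}(2), each $M_i$ of infinite dimension is homothetic to a space of Table~\ref{table}. Uniqueness follows from the last assertion of Theorem~\ref{derham} and Proposition~\ref{standard}(2).

Conversely, take a Hilbert space and a family of irreducible simply connected symmetric spaces with uniformly bounded sectional curvatures. By polarization, the products of their tangent triples are uniformly bounded. So the Hilbert sum of these triples is a Hilbert triple. It is the tangent triple of a simply connected symmetric space by Proposition~\ref{standard}(3), and this space is the given Hilbertian product by Proposition~\ref{product}.
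\end{proof}

\begin{proof}[Proof of Corollary~\ref{rank}]
An irreducible triple with non-negative curvature operator has a plane of positive sectional curvature, and dually. So the first assertion follows from Theorems~\ref{derham} and~\ref{definite}.

Let $M$ be simply connected, with non-positive sectional curvature and finite rank. Here the rank is the supremum of the dimensions of the totally geodesic Euclidean subspaces. The flat factor of $M$ has finite dimension. Each irreducible factor contributes at least one to the rank, so there are finitely many of them. Those of infinite dimension belong to the left column of Table~\ref{table}. Apart from the first three with $p$ finite, the spaces in this column contain totally geodesic copies of finite dimensional symmetric spaces of arbitrarily large rank. Only the spaces $\calX_\K(p,\kappa)$ remain.
\end{proof}

\end{document}
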